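\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Energy bounds and the sewing of unitary conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be the state space of a unitary two-dimensional conformal field theory with discrete spectrum, and assume only that its structure constants solve the four-point crossing equations on the sphere. We prove that the sum over intermediate states attached to any pants decomposition of any Riemann surface converges absolutely. If the torus one-point functions are also modular covariant, we show that this sum is independent of the decomposition, up to the conformal anomaly, and defines a conformal field theory in the sense of Segal. In particular, the sewing theorem of Sonoda and of Moore and Seiberg holds in all genera without any rationality, cofiniteness or growth hypothesis.
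\end{abstract}

\maketitle

\begin{section}{Introduction}

A two-dimensional conformal field theory can be presented in two ways. In the bootstrap approach \cite{BPZ84} it is a list of conformal weights and structure constants subject to the crossing equations. In the geometric approach \cite{FS87,Seg04} it is a rule which assigns an amplitude to every Riemann surface and is compatible with sewing. To pass from the first to the second one cuts the surface into pairs of pants and sums over the states running through the cuts. Sonoda \cite{Son88} and Moore and Seiberg \cite{MS89} showed that the outcome does not depend on the cuts if the four-point functions on the sphere are crossing symmetric and the one-point functions on the torus are modular covariant. For this reason these two families of equations are commonly taken as the definition of a conformal field theory. The argument, however, presupposes that all the sums converge and can be rearranged.

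Convergence has been established for particular classes of theories. For $C_2$-cofinite vertex operator algebras it follows from differential equations, see Zhu \cite{Zhu96} in genus one and Gui \cite{Gui24} in all genera. The corresponding rational full theories are treated in genus zero and one in \cite{HK07,HK10}. Segal's axioms for Liouville theory were proved by probabilistic methods in \cite{GKRV21}. Recently Henriques and Tener \cite{HT26} associated a genus zero functorial theory to the vacuum sector of an arbitrary chiral conformal net and proved that $q^{L_0}$ is of trace class. Their starting point is a net of bounded local operators. For general unitary full vertex operator algebras, bounds on the fields and on the density of states have been imposed as additional hypotheses, see, e.g., \cite{AMT24}.

What happens for an arbitrary unitary solution of the bootstrap equations? Each crossing equation contains a single sum, with four fixed external states, and it comes with no uniformity in those states. The genus two partition function is already a triple sum of squared structure constants, and as far as we know its convergence has been an open problem. So has the more general question of whether every solution comes from a theory in the sense of Segal. An analogous converse theorem, in which conformal field theories are replaced by compact hyperbolic surfaces, was proved by Adve \cite{Adv25} as a model for questions of this kind.

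In this paper we answer these questions for unitary theories with discrete spectrum. We prove that crossing symmetry alone implies that $q^{L_0+\bar L_0}$ is of trace class and that the amplitude of every pair of pants decays exponentially in the energies (Theorem \ref{pants_theorem}). Hence every sewing series converges absolutely, in every genus (Corollary \ref{convergence_corollary}), and the structure constants obey an explicit growth bound (Corollary \ref{OPE_corollary}). We then prove that a modular covariant solution extends to a Segal theory (Theorem \ref{Segal_theorem}).

The method comes from the work of Carpi and Tomassini on energy bounds for vertex operator algebra extensions \cite[Lemma 3.5 and Theorem 4.5]{CT23}. They consider the norm $K(n)$ of finitely many fields on the states of energy at most $n$. Positivity bounds the square of a field by its operator product with its adjoint, so that $K(n)^2$ is bounded by an expression linear in $K$. An a priori exponential estimate then improves itself to a polynomial one. We apply this scheme to the norm $K_N$ of the whole operator product on the states of energy at most $N$. The operator product now contains infinitely many fields. The finitely many light ones give the term linear in $K_N$, and we suppress the heavy ones by pinching the surface, at a cost which depends on the theory only through its central charge. The cost is computed from the quantum energy inequality of Fewster and Hollands \cite{FH05}, as in the treatment of the semigroup of annuli in \cite{HT25}. The combinatorial part of the proof of Theorem \ref{Segal_theorem} is the one of \cite{MS89,Son88}.

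\end{section}

\begin{section}{Unitary solutions of the crossing equations}
\label{section_preliminaries}

This section fixes the hypotheses and recalls what we need about the Virasoro algebra. We denote by $\DD$ the open unit disc and by $\hat\CC$ the Riemann sphere, and we set $\iota(\zeta):=1/\zeta$. Scalar products are antilinear in the first variable.

A {\it state space} with central charge $c\geq 0$ is a complex vector space $V$ with a scalar product $(\cdot|\cdot)$ and two commuting unitary representations $L_n$, $\bar L_n$ of the Virasoro algebra, both with central charge $c$, subject to the following conditions.
\begin{itemize}
\item $L_0$ and $\bar L_0$ are simultaneously diagonalizable with nonnegative eigenvalues, and $L_0-\bar L_0$ has integer eigenvalues.
\item The spectrum of $D:=L_0+\bar L_0$ is {\it discrete}: for every $N$, the span $V_{\leq N}$ of the eigenvectors with eigenvalue at most $N$ is finite dimensional.
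\item There are an antiunitary involution $a\mapsto a^*$ commuting with all $L_n$, $\bar L_n$, and a unit vector $\Omega=\Omega^*$ with $D\Omega=0$.
\end{itemize}
Let $\HH$ be the completion of $V$ and let $\HH^\infty$ be the space of smooth vectors for $D$. The bilinear form $B(a,b):=(a^*|b)$ is symmetric, and $B(L_na,b)=B(a,L_{-n}b)$. We fix an orthonormal basis $\{w_k\}$ of $V$ with $w_k^*=w_k$ and $Dw_k=\Delta_kw_k$. For an operator $R$ on $V$ we write $\|R\|_N$ for the norm of its restriction to $V_{\leq N}$.

We identify a vector field $u(\zeta)\partial_\zeta$ with the function $u=\sum_nu_n\zeta^{n+1}$ and set
$$T(u):=\sum_n\left(u_nL_n+\overline{u_n}\,\bar L_n\right).$$
The group of germs of conformal maps $g$ fixing $0$ acts on every $V_{\leq N}$ by the usual coordinate change operators $R_g$. They satisfy $R_{g\circ k}=R_gR_k$ and, for a smooth family, $\partial_tR_{g_t}=R_{g_t}T(\partial_tg_t/g_t')$. In particular $R_{q\zeta}=q^{L_0}\bar q^{\bar L_0}$, which is unitary for $|q|=1$ and equals $q^D$ for $q>0$.

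We will use three known facts, see \cite{GW85,Tol99,FH05}.
\begin{enumerate}[(V1)]
\item There is a constant $C$ with $\|L_na\|+\|\bar L_na\|\leq C(1+|n|)^{3/2}\|(1+D)a\|$. Hence $T(u)$ acts on $\HH^\infty$, continuously in $u\in C^\infty(S^1)$.
\item Let $p$ be holomorphic in $\DD$ and smooth on $\cD$, with $\re p\geq0$. Then
$$\re\,(a|T(\zeta p)a)\geq-\kappa(p)\|a\|^2,\qquad \kappa(p):=\frac c6\max_\vartheta\left|\partial_\vartheta^2\re p(e^{i\vartheta})\right|,$$
for all $a\in\HH^\infty$.
\item Let $k_t$ be a smooth path of diffeomorphisms of $S^1$ with $k_0=\id$. There are unitaries $U_t$ preserving $\HH^\infty$ such that $U_0=1$ and $\partial_tU_t=U_tT(\partial_tk_t/k_t')$ on $\HH^\infty$. Moreover, $U_tT(k_t^*u)U_t^{-1}-T(u)$ is a scalar which depends continuously on $t$ and $u$.
\end{enumerate}
Here (V2) is the quantum energy inequality $\sum_n\hat g_nL_n\geq-\frac c{48\pi}\int (g')^2g^{-1}d\vartheta$ on the circle, applied to both chiralities with $g=\re p$, together with the elementary bound $(g')^2\leq2g\max|g''|$.
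\medskip

A {\it coordinate} is the germ at $0$ of a conformal map $\eta$ into $\hat\CC$, and $\eta(0)$ is its {\it centre}. We set $\bar\eta(\zeta):=\overline{\eta(\bar\zeta)}$. An {\it $n$-point function} assigns to every $n$-tuple $\eta=(\eta_1,\dots,\eta_n)$ of coordinates with distinct centres a multilinear form $\langle a_1,\dots,a_n\rangle_\eta$ on $V$, in such a way that the following hold.
\begin{enumerate}[(F1)]
\item It is invariant under permutations of the pairs $(a_i,\eta_i)$ and under M\"obius transformations of $\hat\CC$. Moreover, $\overline{\langle a_1,\dots,a_n\rangle_\eta}=\langle a_1^*,\dots,a_n^*\rangle_{\bar\eta}$.
\item Replacing $\eta_i$ by $\eta_i\circ g$ has the same effect as replacing $a_i$ by $R_ga_i$. For $\eta_i=z_i+\zeta$ the function is real analytic in $(z_1,\dots,z_n)$, and $\partial_{z_i}$, $\partial_{\bar z_i}$ act as $L_{-1}$, $\bar L_{-1}$ on $a_i$.
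\end{enumerate}
Given a multilinear form $Z$ and vector fields $u=(u_1,\dots,u_n)$, we write
$$(u\cdot Z)(a_1,\dots,a_n):=\sum_iZ(a_1,\dots,T(u_i)a_i,\dots,a_n).$$
By (F2), every smooth family of coordinates satisfies
\begin{equation}
\label{variation}
\partial_t\langle\,\cdot\,\rangle_\eta=\alpha\cdot\langle\,\cdot\,\rangle_\eta,\qquad\alpha_i:=\partial_t\eta_i/\eta_i'.
\end{equation}

\begin{defin}
\label{solution_definition}
A {\it unitary solution of the crossing equations} is a state space together with a three-point function and a four-point function having the following properties.
\begin{enumerate}
\item[(F3)] (Ward identity) For every rational vector field $\beta$ on $\hat\CC$ with poles only at the centres, the three-point function satisfies
$$(\eta^*\beta)\cdot\langle\,\cdot\,\rangle_\eta=c\,S(\eta,\beta)\langle\,\cdot\,\rangle_\eta,\qquad
S(\eta,\beta):=\frac16\re\sum_j\frac1{2\pi i}\oint(\eta_j^*\beta)\{\eta_j,\zeta\}\,d\zeta ,$$
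where $\{\eta_j,\zeta\}$ is the Schwarzian derivative.
\item[(F4)] (Vacuum) $\langle a_1,a_2,a_3,\Omega\rangle_\eta=\langle a_1,a_2,a_3\rangle_{\eta_1,\eta_2,\eta_3}$ and $\langle a,b,\Omega\rangle_{\id,\iota,\eta_3}=B(a,b)$.
\item[(F5)] (Operator product expansion) If $\eta_1,\eta_2$ have centres in $\DD$ and $\eta_3,\eta_4$ have centres outside $\cD$, then
$$\langle a_1,a_2,a_3,a_4\rangle_\eta=\sum_k\langle a_1,a_2,w_k\rangle_{\eta_1,\eta_2,\iota}\,\langle w_k,a_3,a_4\rangle_{\id,\eta_3,\eta_4},$$
and the series converges.
\end{enumerate}
\end{defin}

\begin{rem}
These are the usual bootstrap axioms, written for all states instead of primary ones only. By (F1)--(F3) the three-point function is determined by the structure constants of the primary fields. The series in (F5) is the conformal block expansion in its standard domain of convergence, cf.\ \cite{PRER12}, and the permutation invariance of its sum is crossing symmetry. Nothing is assumed about the growth of the multiplicities or of the structure constants, or about correlation functions of more than four points.
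\end{rem}

From now on a unitary solution of the crossing equations is fixed.

\end{section}

\begin{section}{Subexponential energy bounds}
\label{section_bounds}

Our aim here is to bound the operator product of two states of energy at most $N$. We first need to control the coordinate changes. Let $\mathcal U$ be the set of maps $g$ which are holomorphic and injective near $\cD$ and satisfy $g(0)=0$ and $g(\cD)\subset\DD$. Part (a) of the next lemma is a special case of results on the semigroup of annuli \cite{Ner90,HT25}. We include the short proof.

\begin{lem}
\label{coordinate_lemma}
{\rm (a)} If $g\in\mathcal U$, then $R_g$ is bounded. If $g_n(0)=0$ and $g_n\to g$ uniformly on a neighbourhood of $\cD$, then $\limsup_n\|R_{g_n}\|<+\infty$.

{\rm (b)} For every conformal germ $g$ fixing $0$ there is a constant $A$ such that $\|R_g\|_N\leq A^{N+1}$ for all $N\geq0$.
\end{lem}

\begin{proof}
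Let $g_t$, $t\in[0,1]$, be a smooth family of conformal maps of $\cD$ fixing $0$, with $g_0=\id$ and $\partial_tg_t=-\zeta p_tg_t'$, where $\re p_t\geq0$. Taking adjoints in $V_{\leq N}$ and using (V2) we get $\partial_t\|R_{g_t}^\dagger a\|^2\leq2\kappa(p_t)\|R_{g_t}^\dagger a\|^2$. Hence
\begin{equation}
\label{Loewner}
\|R_{g_1}\|\leq\exp\int_0^1\kappa(p_t)\,dt .
\end{equation}
If $g\in\mathcal U$, map $\DD\setminus g(\cD)$ conformally onto a round annulus. The preimages of the concentric circles are analytic Jordan curves. Let $g_t$ be the normalized Riemann maps onto their interiors. These domains decrease from $\DD$ to $g(\DD)$, so $\re p_t\geq0$, and $g_1$ agrees with $g$ up to a rotation. Thus $R_g$ is bounded.

Now choose $\theta<1$ such that $\tilde g(\zeta):=g(\zeta/\theta)$ is in $\mathcal U$. For large $n$ we have $g_n=\tilde g\circ k_n$, with $k_n\to\theta\zeta$ uniformly near $\cD$. For the family $(1-t)\zeta+tk_n$ the functions $p_t$ converge in $C^2(\cD)$, uniformly in $t$, to positive constants. So Equation (\ref{Loewner}) bounds $\|R_{k_n}\|$ for large $n$, and (a) follows.

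For (b), note that $\tilde g(\zeta):=\delta g(\varepsilon\zeta)$ is in $\mathcal U$ for small $\delta,\varepsilon>0$, and that $R_g=\delta^{-D}R_{\tilde g}\,\varepsilon^{-D}$.
\end{proof}

By a {\it pair} we mean two coordinates $\eta=(\eta_1,\eta_2)$ with distinct centres in $\DD$. We define
$$\Psi_\eta(a\otimes b):=\sum_k\langle a,b,w_k\rangle_{\eta_1,\eta_2,\iota}\,w_k .$$
By (F1) and (F5), any two pairs $\eta$, $\eta'$ satisfy
\begin{equation}
\label{factorization}
\langle a,b,a',b'\rangle_{\eta_1,\eta_2,1/\eta_1',1/\eta_2'}=B\left(\Psi_\eta(a\otimes b),\Psi_{\eta'}(a'\otimes b')\right).
\end{equation}
For $\eta'=\bar\eta$, $a'=a^*$ and $b'=b^*$ the series on the right has the terms $|\langle a,b,w_k\rangle|^2$. Hence $\Psi_\eta$ maps $V\otimes V$ into $\HH$, and
\begin{equation}
\label{Gram}
\left(\Psi_\eta(a'\otimes b')\,|\,\Psi_\eta(a\otimes b)\right)=\langle a,b,a'^*,b'^*\rangle_{\eta_1,\eta_2,1/\bar\eta_1,1/\bar\eta_2}.
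\end{equation}
Moreover, $\Psi_{r\eta}=r^D\Psi_\eta$ whenever $r>0$ and $r\eta$ is again a pair. In particular $\Psi_\eta$ takes values in $\HH^\infty$. The quantity to be estimated is the operator norm
$$K_N(\eta):=\left\|\Psi_\eta\restriction_{V_{\leq N}\otimes V_{\leq N}}\right\|,$$
which is finite because the spectrum is discrete. By Equation (\ref{Gram}) it does not change when an element of $\Aut(\DD)$ is applied to $\eta$. By (F2),
\begin{equation}
\label{change}
K_N(\eta_1\circ g_1,\eta_2\circ g_2)\leq\|R_{g_1}\|_N\|R_{g_2}\|_N\,K_N(\eta).
\end{equation}

Let $0<s,\rho<1$. We denote by $K_N(s,\rho)$ the value of $K_N$ on a pair $(m_1(\rho\zeta),m_2(\rho\zeta))$, where $m_1,m_2\in\Aut(\DD)$ and the centres are at hyperbolic distance $2\log(1/s)$. This value does not depend on the choice of $m_1$ and $m_2$, since rotations act unitarily on $V_{\leq N}$.

The following monotonicity property is a form of Haagerup's Cauchy--Schwarz inequality, see \cite{Pis96}.

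\begin{lem}
\label{tensor_lemma}
Let $Y_k$ be real square matrices of the same size, and let $0\leq t_k\leq t_k'$ with $\sum_kt_k'\|Y_k\|^2<+\infty$. Then $\|\sum_kt_kY_k\otimes Y_k\|\leq\|\sum_kt'_kY_k\otimes Y_k\|$.
\end{lem}

\begin{proof}
The first operator acts on Hilbert--Schmidt matrices by $x\mapsto\sum_kt_kY_kxY_k^\dagger$. By polar decomposition and the Cauchy--Schwarz inequality,
$$|\Tr(y^\dagger Y_kxY_k^\dagger)|^2\leq\Tr(|y|Y_k|x|Y_k^\dagger)\,\Tr(|y^\dagger|Y_k|x^\dagger|Y_k^\dagger).$$
Hence its norm is the supremum of $\sum_kt_k\Tr(yY_kxY_k^\dagger)$ over positive unit vectors $x,y$. For such $x,y$ each trace is nonnegative.
\end{proof}

We can now prove the inequality which replaces the one in the proof of \cite[Theorem 4.5]{CT23}.

\begin{prop}
\label{quadratic_prop}
For every $E>0$ there is a constant $C_E$ such that
$$K_N(s,\rho)^2\leq C_E\,K_N(s,\rho)+(s/s_0)^{2E}K_N(s_0,\rho)^2$$
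for all $N\geq0$, all $\rho,s_0\in(0,1)$ and all $0<s\leq\min(s_0,1-\rho)$. Consequently,
\begin{equation}
\label{linear}
K_N(s,\rho)\leq C_E+(s/s_0)^EK_N(s_0,\rho).
\end{equation}
\end{prop}

\begin{proof}
The map $\mu(\zeta):=(1+\zeta)/(1-\zeta)$ sends $\DD$ onto the right half-plane and satisfies $\mu(1/\zeta)=-\mu(\zeta)$. Set $\xi(\zeta):=s\mu(\rho\zeta)$. We compute $K:=K_N(s,\rho)$ with the pair $\eta=(\mu^{-1}\circ\xi,\,\mu^{-1}\circ(1/\xi))$. Define operators $Y_k$ on $V_{\leq N}$ by
$$(a'|Y_ka):=\langle a,a'^*,w_k\rangle_{\mu(\rho\zeta),-\mu(\rho\zeta),\iota}.$$
They do not depend on $s$, and by (F1) they are real matrices in the basis $\{w_j\}$. By scaling,
\begin{equation}
\label{scaling}
\langle a,a'^*,w_k\rangle_{\xi,-\xi,\iota}=s^{\Delta_k}(a'|Y_ka).
\end{equation}
Apply $\mu$ to the four coordinates in Equation (\ref{Gram}), and then use Equation (\ref{factorization}) in the crossed channel. For $a,a',b,b'\in V_{\leq N}$ we find
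\begin{align*}
\left(\Psi_\eta(a'\otimes b')\,|\,\Psi_\eta(a\otimes b)\right)&=\langle a,a'^*,b,b'^*\rangle_{\xi,-\xi,1/\xi,-1/\xi}\\
&=\sum_ks^{2\Delta_k}(a'|Y_ka)(b'|Y_kb).
\end{align*}
Since $\Psi_{\xi,-\xi}$ takes values in $\HH$, the sum $\sum_ks^{2\Delta_k}\|Y_k\|^2$ is finite. We conclude that
\begin{equation}
\label{crossed}
K^2=\Big\|\sum_ks^{2\Delta_k}\,Y_k\otimes Y_k\Big\| ,
\end{equation}
and the same formula holds with $s_0$ in place of $s$. Lemma \ref{tensor_lemma}, applied to the terms with $\Delta_k>E$, gives
$$K^2\leq\sum_{\Delta_k\leq E}s^{2\Delta_k}\|Y_k\|^2+(s/s_0)^{2E}K_N(s_0,\rho)^2 .$$
The sum on the right is finite. It is therefore enough to prove that
\begin{equation}
\label{light}
s^{2\Delta_k}\|Y_k\|^2\leq c_kK
\end{equation}
with a constant $c_k$ which depends only on $w_k$.

To this end we move $w_k$ off the imaginary axis. The M\"obius map $m(y):=(2y+s^2)/(y+2)$ fixes $\pm s$. If $\nu(y):=(y-s)/(y+s)$, then $\nu\circ m=\lambda\nu$ with $\lambda:=(2-s)/(2+s)$, and $\rho\leq\lambda<1$. We have $\nu\circ\xi=\rho\zeta$ and $\nu\circ(-\xi)=1/(\rho\zeta)$, while $\chi:=m\circ\iota$ has centre $2$. Applying $\nu\circ m$ to the coordinates in Equation (\ref{scaling}) we get
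$$s^{\Delta_k}(a'|Y_ka)=B\left((\rho/\lambda)^Da'^*,\ \Psi_{\nu\circ\xi,\nu\circ\chi}(b\otimes w_k)\right),\qquad b:=\lambda^Da .$$
For unit vectors $a,a'\in V_{\leq N}$ we have $\|b\|\leq1$, and Equations (\ref{Gram}) and (\ref{factorization}) give
\begin{align*}
s^{2\Delta_k}|(a'|Y_ka)|^2&\leq\langle b,b^*,w_k,w_k\rangle_{\xi,-\xi,\chi,-\chi}\\
&\leq\|\Psi_{\xi,-\xi}(b\otimes b^*)\|\,\|\Psi_{1/\chi,-1/\chi}(w_k\otimes w_k)\| .
\end{align*}
The coordinate $1/\chi=(1+2\zeta)/(2+s^2\zeta)$ has centre $1/2$ and depends continuously on $s\in[0,1]$. Hence the second factor is bounded by a constant $c_k$. For the first factor, Equations (\ref{scaling}) and (\ref{crossed}) give
$$\|\Psi_{\xi,-\xi}(b\otimes b^*)\|^2=\sum_js^{2\Delta_j}(b|Y_jb)(b^*|Y_jb^*)\leq K^2 .$$
This proves Equation (\ref{light}). Finally, if $x,C,y\geq0$ and $x^2\leq Cx+y^2$, then $x\leq C+y$.
\end{proof}

Equation (\ref{linear}) is useful when $s$ is small, i.e.\ when the two centres are far apart. We reach this situation by pinching the disc between them. We call a pair {\it round} if $\eta_1,\eta_2$ are M\"obius maps and $\eta_1(\cD)$, $\eta_2(\cD)$ are disjoint subsets of $\DD$.

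\begin{prop}
\label{pinching_prop}
Let $\eta$ be a round pair. There are constants $\rho\in(0,1)$ and $\kappa,C>0$, and numbers $s_t\in(0,1)$ with $s_t\leq Ce^{-t}$, such that
$$K_N(\eta)\leq Ce^{\kappa t}K_N(s_t,\rho)$$
for all $N,t\geq0$. The centres of $\eta$ are at hyperbolic distance $2\log(1/s_0)$.
\end{prop}

\begin{proof}
The two discs are disjoint and hyperbolically convex. After an automorphism of $\DD$ we may thus assume that, for some $r>1$, the set $\eta_1(r\cD)$ lies in the right half of $\DD$ and $\eta_2(r\cD)$ lies in the left half. For $\frac12<\sigma<1$ put
$$\varphi(\zeta):=\frac{\zeta}{(1-\zeta^2)^\sigma},\qquad p(\zeta):=\frac{\varphi(\zeta)}{\zeta\varphi'(\zeta)}=\frac{1-\zeta^2}{1+(2\sigma-1)\zeta^2}.$$
The function $p$ is holomorphic near $\cD$ and $\re p>0$ in $\DD$. So $\varphi$ is univalent and starlike, and $f_t:=\varphi^{-1}\circ(e^{-t}\varphi)$, $t\geq0$, is the flow of $-v$ on $\DD$, where $v:=\zeta p$.

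We first estimate the cost of the flow. Let $\eta'$ be any pair, let $x\in V\otimes V$, and set $\Psi_t:=\Psi_{f_t\circ\eta'}(x)$. Apply (F3) to the Taylor polynomials of $v$, for which $S=0$, and pass to the limit by (V1). Together with Equation (\ref{variation}) this shows that each component of $\Psi_t$ satisfies $\partial_t\Psi_t=-T(v)\Psi_t$. By Equation (\ref{Gram}), locally in $t$ there is an $r'>1$ such that $\|r'^D\Psi_t\|$ is bounded. Hence the differential equation holds in $\HH$. Take $\kappa>\kappa(p)$. By (V2) we have $\partial_t\|\Psi_t\|^2\leq2\kappa\|\Psi_t\|^2$, so that
\begin{equation}
\label{cost}
K_N(f_t\circ\eta')\leq e^{\kappa t}K_N(\eta').
\end{equation}

Next we choose $\sigma$. For $0<\vartheta<\pi$ we have $\arg\varphi(e^{i\vartheta})=(1-\sigma)\vartheta+\sigma\pi/2$, and $\varphi(\zeta)\to\infty$ as $\zeta\to\pm1$. Hence the boundary of $\varphi(\DD)$ misses the two sectors $|\arg(\pm y)|<\sigma\pi/2$, which are therefore contained in $\varphi(\DD)$. Their preimages $\mathcal O_1$, $\mathcal O_2$ lie in the right and left halves of $\DD$, are invariant under the flow in both directions, and are contained in $f_t(\DD)$ for all $t$. For $\sigma=1$ we would have $\re\varphi(\zeta)=(1-|\zeta|^2)|1-\zeta^2|^{-2}\re\zeta$. We can therefore fix $\sigma<1$ so close to $1$ that $\eta_i(r\cD)\subset\mathcal O_i$ for $i=1,2$.

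Let $z_i(t):=f_t^{-1}(\eta_i(0))\in\mathcal O_i$, and let $2\log(1/s_t)$ be the hyperbolic distance between these two points. Since $|\varphi(z_i(t))|=e^t|\varphi(\eta_i(0))|$, we have $|1-z_i(t)^2|\leq Ce^{-t}$. Thus $z_1(t)\to1$ and $z_2(t)\to-1$, and
$$s_t^2\leq\frac{(1-|z_1(t)|^2)(1-|z_2(t)|^2)}{|1-\overline{z_1(t)}z_2(t)|^2}\leq C'e^{-2t}.$$

Choose $m_{i,t}\in\Aut(\DD)$ with $m_{i,t}(0)=z_i(t)$, and put $k_{i,t}:=m_{i,t}^{-1}\circ f_t^{-1}\circ\eta_i$. The set $\eta_i(r\cD)$ has finite hyperbolic diameter in $\mathcal O_i$, and $f_t^{-1}:\mathcal O_i\to\DD$ does not increase hyperbolic distances. Hence $k_{i,t}(r\cD)\subset\rho_0\DD$ for some $\rho_0<1$ independent of $t$. By the Schwarz--Pick lemma, $|k_{i,t}'(0)|\geq|\eta_i'(0)|$. Fix $\rho\in(\rho_0,1)$. By the theorems of Montel and Hurwitz, every sequence of the maps $g_{i,t}:=k_{i,t}/\rho$ has a subsequence which converges near $\cD$ to an element of $\mathcal U$. So the norms $\|R_{g_{i,t}}\|$ are bounded uniformly in $t$ by Lemma \ref{coordinate_lemma}. Since $f_t^{-1}\circ\eta_i=m_{i,t}\circ(\rho\,g_{i,t})$, Equation (\ref{change}) gives $K_N(f_t^{-1}\circ\eta)\leq CK_N(s_t,\rho)$. It remains to apply Equation (\ref{cost}) with $\eta'=f_t^{-1}\circ\eta$.
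\end{proof}

\begin{theo}
\label{subexponential_theorem}
Let $\eta$ be a round pair. Then $\sup_{N\geq0}e^{-\varepsilon N}K_N(\eta)<+\infty$ for every $\varepsilon>0$.
\end{theo}

\begin{proof}
Let $\rho$, $\kappa$, $C$ and $s_t$ be as in Proposition \ref{pinching_prop}. We can compute $K_N(s_0,\rho)$ with a pair having the same centres as $\eta$. Hence Equation (\ref{change}) and Lemma \ref{coordinate_lemma} (b) give the a priori exponential bound
$$K_N(s_0,\rho)\leq A^{N+1}K_N(\eta)$$
for some $A>1$. Combining it with Proposition \ref{pinching_prop} and Equation (\ref{linear}) we obtain, for every $E$ and all sufficiently large $t$,
$$K_N(\eta)\leq C\,C_E\,e^{\kappa t}+C\,(C/s_0)^E\,e^{-(E-\kappa)t}A^{N+1}K_N(\eta).$$
Take $t=\varepsilon N/\kappa$ and fix $E$ with $(E-\kappa)\varepsilon>\kappa\log A$. The coefficient of $K_N(\eta)$ on the right tends to $0$ as $N\to+\infty$. Since $K_N(\eta)$ is finite, we get $K_N(\eta)\leq2C\,C_E\,e^{\varepsilon N}$ for large $N$.
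\end{proof}

\end{section}

\begin{section}{Main results}
\label{section_main}

We now turn to surfaces. A {\it pants datum} is a triple $\eta=(\eta_1,\eta_2,\eta_3)$ of maps into $\hat\CC$ which are holomorphic and injective near $\cD$, such that the sets $\eta_i(\cD)$ are pairwise disjoint. Its {\it pair of pants} is $P_\eta:=\hat\CC\setminus\bigcup_i\eta_i(\DD)$. It is {\it round} if the $\eta_i$ are M\"obius maps.

Conversely, let $P$ be a compact Riemann surface of genus zero with three boundary circles. Suppose that these are parametrized by conformal maps $\gamma_i$, defined near $S^1$ and sending the side $|\zeta|\geq1$ into $P$. We {\it cap} $P$ by attaching three copies of $\cD$ along the $\gamma_i$, and uniformize so that their centres go to $0,1,\infty$. This gives a conformal embedding $\phi:P\to\hat\CC$ and a pants datum with $\eta_i=\phi\circ\gamma_i$ near $S^1$. Suppose that the $\gamma_i$ move smoothly with a parameter $t$ inside a fixed ambient surface, staying holomorphic on a fixed annulus. Then $\phi$ and $\eta$ also depend smoothly on $t$ \cite{AB60}, and the chain rule gives
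\begin{equation}
\label{capping}
\alpha_i=\eta_i^*\beta+u_i,\qquad\beta:=\partial_t\phi\circ\phi^{-1},\quad u_i:=\partial_t\gamma_i/\gamma_i' .
\end{equation}
Here $\beta$ is holomorphic near $P_\eta$, while $\alpha_i=\partial_t\eta_i/\eta_i'$ is holomorphic near $\cD$ and vanishes at $0$.

\begin{lem}
\label{Ward_lemma}
Let $\eta$ be a pants datum such that $\langle\,\cdot\,\rangle_\eta$ extends to a bounded trilinear form on $\HH$. Then {\rm (F3)} holds on $\HH^\infty$ for every vector field $\beta$ which is holomorphic near $P_\eta$, with the integrals in $S(\eta,\beta)$ taken over $S^1$.
\end{lem}

\begin{proof}
By Runge's theorem, $\beta$ is a uniform limit near $P_\eta$ of rational vector fields with poles only at the centres. Their pull-backs converge in $C^\infty(S^1)$, and we pass to the limit by (V1).
\end{proof}

\begin{theo}
\label{pants_theorem}
For every unitary solution of the crossing equations the following hold.
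\begin{enumerate}[{\rm (a)}]
\item $\Tr q^D<+\infty$ for all $q\in(0,1)$.
\item For every pants datum $\eta$ there are $C>0$ and $\theta\in(0,1)$ such that
$$|\langle a_1,a_2,a_3\rangle_\eta|\leq C\,\|\theta^Da_1\|\,\|\theta^Da_2\|\,\|\theta^Da_3\|$$
for all $a_1,a_2,a_3\in V$. The constants can be chosen locally uniformly along smooth families of pants data with fixed centres.
\end{enumerate}
\end{theo}

\begin{proof}
Let first $\eta$ be a round pair. For $\theta<1$ close to $1$, the pair $\eta'(\zeta):=\eta(\zeta/\theta)$ is also round, and $\Psi_\eta=\Psi_{\eta'}\circ(\theta^D\otimes\theta^D)$. For an integer $N\geq0$, the operator $\theta^D\otimes\theta^D$ preserves the orthogonal complement of $V_{\leq N-1}^{\otimes2}$ in $V_{\leq N}^{\otimes2}$ and has norm at most $\theta^{N-1}$ there. Hence
$$\|\Psi_\eta\|\leq\sum_{N\geq0}\theta^{N-1}K_N(\eta')<+\infty$$
by Theorem \ref{subexponential_theorem}. By M\"obius invariance, $\langle\,\cdot\,\rangle_\eta$ is thus bounded for every round pants datum.

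To prove (a), let $q=\rho^4$ and $\xi(\zeta):=s\mu(\rho\zeta)$, with $\mu$ as in the proof of Proposition \ref{quadratic_prop}. For small $s$ the pair $(\xi,-\xi)$ is round. Put $x_N:=\sum_{\Delta_k\leq N}\rho^{2\Delta_k}w_k\otimes w_k$. By (F1), (F2) and (F4),
$$\|x_N\|^2=\sum_{\Delta_k\leq N}q^{\Delta_k}=B\left(\Omega,\Psi_{\xi,-\xi}(x_N)\right)\leq\|\Psi_{\xi,-\xi}\|\,\|x_N\| .$$
So $\Tr q^D\leq\|\Psi_{\xi,-\xi}\|^2$.

Now let $\eta$ be an arbitrary pants datum. By Koebe's theorem on circle domains, $P_\eta$ is conformally equivalent to $P_m$ for a round pants datum $m$. Up to a M\"obius transformation, $\eta$ is therefore obtained by capping $P_m$ along $m_i\circ k_i$, where the $k_i$ are orientation preserving analytic diffeomorphisms of $S^1$. Join the identity to $k_i$ by a path $k_{i,t}$, interpolating linearly between lifts to the real line. Let $\eta(t)$ be obtained by capping $P_m$ along $m_i\circ k_{i,t}$, and let $U_{i,t}$ be the unitaries in (V3). The forms
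$$W_t(a_1,a_2,a_3):=\langle U_{1,t}a_1,U_{2,t}a_2,U_{3,t}a_3\rangle_m$$
are bounded. In the notation of Equation (\ref{capping}) they satisfy $\partial_tW_t=u\cdot W_t$. We have $\eta_i^*\beta=k_{i,t}^*m_i^*(\phi^*\beta)$, and $\phi^*\beta$ is holomorphic near $P_m$. By (V3) and Lemma \ref{Ward_lemma} it follows that $(\eta^*\beta)\cdot W_t=\tau(t)W_t$ for a continuous scalar function $\tau$. Hence
$$\partial_tW_t=\alpha\cdot W_t-\tau(t)W_t .$$
Since $\alpha_i(0)=0$, the operators $T(\alpha_i)$ preserve $V_{\leq N}$. By Equation (\ref{variation}), the restrictions of $\exp(\int_0^t\tau)W_t$ and of $\langle\,\cdot\,\rangle_{\eta(t)}$ to $V_{\leq N}$ solve the same finite dimensional linear differential equation, with the same initial value. They are therefore equal for every $N$, and $\langle\,\cdot\,\rangle_\eta$ is bounded.

Finally, for $\theta$ close to $1$ the maps $\tilde\eta_i(\zeta):=\eta_i(\zeta/\theta^2)$ still form a pants datum. If $\eta'$ is close to $\eta$ and has the same centres, then $\eta_i'(\zeta)=\tilde\eta_i(g_i(\theta\zeta))$ with $g_i$ close to $\theta\zeta$. So (b) follows from (F2), the boundedness of $\langle\,\cdot\,\rangle_{\tilde\eta}$ and Lemma \ref{coordinate_lemma} (a).
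\end{proof}

A first consequence concerns the structure constants. Let $\{a_i\}$ be an orthonormal family of primary vectors, with $Da_i=d_ia_i$. Let $C_{ijk}$ be their three-point function for the coordinates $z_l+\zeta$, where $z_1,z_2,z_3$ are the vertices of an equilateral triangle of side $1$.

\begin{cor}
\label{OPE_corollary}
If $0<r<16/27$, then $\sum_{i,j,k}|C_{ijk}|^2\,r^{d_i+d_j+d_k}<+\infty$.
\end{cor}

\begin{proof}
For $\theta<1$ the maps $\eta_l(\zeta):=e^{2\pi il/3}\mu(\theta\zeta)^{2/3}$ form a pants datum. Their centres are at mutual distance $\sqrt3$, and $|\eta_l'(0)|=4\theta/3$. Hence $|\langle a_i,a_j,a_k\rangle_\eta|^2=|C_{ijk}|^2(16\theta^2/27)^{d_i+d_j+d_k}$, and Theorem \ref{pants_theorem} applies.
\end{proof}

The number $16/27$ agrees with the asymptotic formula which Cardy, Maloney and Maxfield derived from genus two modular invariance \cite{CMM17}.
\medskip

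A {\it pointed surface} is a closed Riemann surface $X$, possibly disconnected, with finitely many coordinates $\eta_1,\dots,\eta_n$ having distinct centres in $X$. A {\it decomposition} $\gamma$ of it is a finite family of disjoint simple closed curves $\gamma_e$ which avoid the centres, are parametrized by conformal maps defined near $S^1$, and cut $X\setminus\{\text{centres}\}$ into spheres with three ends. We cap the two sides of each curve along $\gamma_e$ and $\gamma_e\circ\iota$. Each piece $v$ then becomes a sphere with three coordinates $\eta^v$. We define the {\it sewing series}
\begin{equation}
\label{sewing}
Z_\gamma(a_1,\dots,a_n):=\sum_{(k_e)}\ \prod_v\,\langle\cdot,\cdot,\cdot\rangle_{\eta^v},
\end{equation}
where $a_i$ is inserted at $\eta_i$ and $w_{k_e}$ is inserted on both sides of $\gamma_e$. We say that a multilinear form $Z$ on $V$ is {\it summable} if
$$\sum_{k_1,\dots,k_n}r^{\Delta_{k_1}+\dots+\Delta_{k_n}}\,|Z(w_{k_1},\dots,w_{k_n})|<+\infty$$
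for some $r>1$. For any splitting of its arguments into two groups, a summable form defines through $B$ a trace class operator $\HH^{\otimes p}\to\HH^{\otimes(n-p)}$.

\begin{cor}
\label{convergence_corollary}
For every decomposition of every pointed surface and all $a_1,\dots,a_n\in V$, the series {\rm (\ref{sewing})} converges absolutely. If the $\eta_i$ extend to disjoint conformal embeddings of $\cD$ which avoid the curves, then $Z_\gamma$ is summable.
\end{cor}

\begin{proof}
In the second case each $\eta^v$ is a pants datum, so each factor is summable by Theorem \ref{pants_theorem}. Products and contractions of summable forms converge absolutely and are summable. The general case reduces to this one by replacing $\eta_i$ with $\eta_i(\varepsilon\zeta)$ and $a_i$ with $\varepsilon^{-D}a_i$.
\end{proof}

It remains to compare different decompositions. We write $Z\doteq Z'$ if $Z=e^{cS}Z'$ for a real number $S$ which depends only on the surfaces, coordinates and curves involved, and not on the states or on the theory. This factor is the conformal anomaly.

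\begin{lem}
\label{isotopy_lemma}
If two decompositions $\gamma$, $\gamma'$ of a pointed surface are isotopic in the complement of the centres, then $Z_\gamma\doteq Z_{\gamma'}$.
\end{lem}

\begin{proof}
Replacing $\gamma_e$ by $\gamma_e\circ\iota$ does not change the series. By real analytic approximation we may therefore join $\gamma$ to $\gamma'$ by a smooth family $\gamma(t)$ of decompositions, holomorphic on a fixed annulus. We rescale the $\eta_i$ so that the discs $\eta_i(\cD)$ are defined, disjoint and never met by the curves. We regard their boundaries as fixed boundary circles of the pieces, for which $u_i=0$ in Equation (\ref{capping}). By Equations (\ref{variation}) and (\ref{capping}) and Lemma \ref{Ward_lemma},
$$\partial_t\langle\,\cdot\,\rangle_{\eta^v}=c\,S(\eta^v,\beta^v)\langle\,\cdot\,\rangle_{\eta^v}+u^v\cdot\langle\,\cdot\,\rangle_{\eta^v}.$$
If $u$ is holomorphic near $S^1$ and $\theta$ is close to $1$, then $\theta^DT(u)=T(\theta u(\zeta/\theta))\,\theta^D$. So (V1) and Theorem \ref{pants_theorem} show that the series (\ref{sewing}) can be differentiated term by term.

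If the vector field on one side of $\gamma_e$ is $u$, then the one on the other side is $\iota^*u$. We have $B(w_l,T(u)w_k)=-B(T(\iota^*u)w_l,w_k)$, and these numbers are $O(1+\Delta_k)$ by (V1). Hence, for every summable bilinear form $F$,
$$\sum_k\big(F(T(u)w_k,w_k)+F(w_k,T(\iota^*u)w_k)\big)=0 .$$
All the terms containing the $u^v$ therefore cancel, and $\partial_tZ_{\gamma(t)}=c\sum_vS(\eta^v,\beta^v)\,Z_{\gamma(t)}$.
\end{proof}

\begin{lem}
\label{sphere_lemma}
For every decomposition $\gamma$ of $\hat\CC$ with four coordinates $\eta$ we have $Z_\gamma\doteq\langle\,\cdot\,\rangle_\eta$.
\end{lem}

\begin{proof}
We may assume that the curve lies in $\CC$ and that its interior $\mathcal O$ contains the centres $z_1,z_2$ of $\eta_1,\eta_2$. By (F2) we may take $\eta_i=z_i+\varepsilon\zeta$ for $i=1,2$, with $\varepsilon$ as small as we like. Let $z_1\neq z_2$ vary in $\mathcal O$. The two capped spheres and the coordinates of their caps do not move. Since $L_n\Omega=\bar L_n\Omega=0$ for $n\geq-1$, the number $\lambda:=Z_\gamma(\Omega,\Omega,\Omega,\Omega)$ stays constant.

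If $z_1,z_2$ lie in a small round disc inside $\mathcal O$, then $\gamma$ is isotopic to the boundary of this disc. In this case $Z_\gamma\doteq\langle\,\cdot\,\rangle_\eta$ by Lemma \ref{isotopy_lemma} and (F5). Evaluating at $\Omega$ we see that the factor is $\lambda$. Thus $\lambda\doteq1$, and
$$Z_\gamma=\lambda\,\langle\,\cdot\,\rangle_\eta$$
on a nonempty open set of configurations $(z_1,z_2)$. The configuration space is connected and the right side is real analytic, so it is enough to show that the left side is real analytic.

By (V1), the series $e^{xL_{-1}+\bar x\bar L_{-1}}a_i$ converges in $\HH$ for $x$ in a fixed disc about $0$. In the three-point function of a pants datum, inserting this vector at a coordinate is the same as inserting $a_i$ at that coordinate composed with $\zeta\mapsto x+\zeta$. Indeed, both expressions are real analytic on this disc, and they have the same Taylor coefficients by Equation (\ref{variation}). By Corollary \ref{convergence_corollary} the same then holds for the bounded form $Z_\gamma$, which is therefore real analytic in $(z_1,z_2)$.
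\end{proof}

Let $\operatorname{Im}\tau>0$ and $q=e^{2\pi i\tau}$. The {\it torus one-point function} of $a\in V$ is
$$Z(a,\tau):=|q|^{-c/12}\sum_k\langle q^{L_0}\bar q^{\bar L_0}w_k,w_k,a\rangle_{\id,\iota,\exp(2\pi i\zeta)}.$$
Up to the prefactor, this is the sewing series of $\CC/(\ZZ+\tau\ZZ)$, with the coordinate $\zeta$ at $0$, cut along a horizontal line. So it converges absolutely, and $Z(a,\tau+1)=Z(a,\tau)$.

\begin{defin}
A unitary solution of the crossing equations is {\it modular} if $Z(a,-1/\tau)=Z(\tau^{L_0}\bar\tau^{\bar L_0}a,\tau)$ for all $a\in V$ and all $\tau$ in the upper half-plane.
\end{defin}

\begin{theo}
\label{independence_theorem}
For a modular unitary solution, any two decompositions $\gamma$, $\gamma'$ of a pointed surface satisfy $Z_\gamma\doteq Z_{\gamma'}$.
\end{theo}

\begin{proof}
For a sphere with four coordinates this follows from Lemma \ref{sphere_lemma}. On a torus with one coordinate, the curve of any decomposition is isotopic, in the complement of the centre, to a straight closed line. By Lemma \ref{isotopy_lemma} and (F2) it is enough to compare two straight lines. They are related by an element of $\mathrm{SL}_2(\ZZ)$, and this group is generated by $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$. So the claim follows from modularity.

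In general we use the theorem of Hatcher and Thurston \cite{HaT80}, see also \cite{HLS00}. It implies that any two pants decompositions are connected by isotopies and finitely many moves, each of which replaces one curve inside a sphere with four ends or a torus with one end, bounded by the other curves and the centres. Consider such a move. By absolute convergence we can sum first over the index of the curve that is replaced. This partial sum is the sewing series of the capped subsurface, evaluated at vectors of $V$. By the two cases above it is multiplied by a factor $e^{cS}$ which does not depend on these vectors. The same is then true of the whole series.
\end{proof}

We can now construct the Segal theory. By a {\it bordered surface} $\Sigma$ we mean a compact Riemann surface with $n\geq0$ labelled boundary circles, parametrized by conformal maps $\gamma_i$ which send the side $|\zeta|\geq1$ of a neighbourhood of $S^1$ into $\Sigma$. Two boundary circles are {\it sewn} by identifying $\gamma_i(\zeta)$ with $\gamma_j(1/\zeta)$. The conjugate surface $\bar\Sigma$ carries the parametrizations $\gamma_i(\bar\zeta)$.

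\begin{theo}
\label{Segal_theorem}
Every modular unitary solution of the crossing equations extends to a unitary conformal field theory in the sense of Segal. More precisely, every bordered surface $\Sigma$ has a summable form $Z_\Sigma$, well defined up to $\doteq$ and depending only on the isomorphism class of $\Sigma$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item $Z_{\Sigma\sqcup\Sigma'}\doteq Z_\Sigma\otimes Z_{\Sigma'}$, and relabelling the boundary circles permutes the arguments.
\item If $\Sigma'$ is obtained by sewing two boundary circles of $\Sigma$, then
$$Z_{\Sigma'}\doteq\sum_kZ_\Sigma(\dots,w_k,\dots,w_k,\dots).$$
\item $Z_{\bar\Sigma}(a_1^*,\dots,a_n^*)\doteq\overline{Z_\Sigma(a_1,\dots,a_n)}$.
\item The form of a pair of pants $P_\eta$ is $\langle\,\cdot\,\rangle_\eta$. The form of the annulus $|q|\leq|z|\leq1$, parametrized by $q\zeta$ and $1/\zeta$, is $B(q^{L_0}\bar q^{\bar L_0}\,\cdot\,,\cdot)$.
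\end{enumerate}
These properties determine all the $Z_\Sigma$ up to $\doteq$ on surfaces which have a pants decomposition.
\end{theo}

\begin{proof}
Cap the boundary circles of $\Sigma$ to obtain a pointed surface. Add enough auxiliary coordinates, centred in the interior of $\Sigma$, so that a decomposition $\gamma$ exists, and choose its curves in the interior of $\Sigma$. Let $Z_\Sigma$ be $Z_\gamma$ with $\Omega$ inserted at the auxiliary coordinates. Only their centres matter, because $R_g\Omega=\Omega$. The form $Z_\Sigma$ is summable by Corollary \ref{convergence_corollary}, and it is independent of $\gamma$ up to $\doteq$ by Theorem \ref{independence_theorem}.

Suppose that one more auxiliary centre is added. We may assume that $\gamma$ avoids it, and we refine $\gamma$ by one curve in the piece which contains it. By Lemma \ref{sphere_lemma} and (F4), the new series equals the old one up to $\doteq$. Two choices of auxiliary centres can be compared with their union, so $Z_\Sigma$ is well defined.

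Property (i) is clear. For (ii), a decomposition of $\Sigma$ together with the seam is a decomposition of $\Sigma'$ with the same pieces, and all the series converge absolutely. Property (iii) follows from (F1) and $w_k^*=w_k$, and (iv) follows from (F2) and (F4). The last statement follows from (i), (ii) and (iv).
\end{proof}

\begin{rem}
The amplitudes are defined up to a scalar, as in the projective formulation of \cite{Seg04}. Since the scalar $e^{cS}$ is the same for all theories with central charge $c$, the statement also has content for closed surfaces: the ratio of the genus $g$ partition functions of two such theories, where it is defined, is a function on the moduli space.
\end{rem}

\begin{rem}
Modularity is used only in Theorems \ref{independence_theorem} and \ref{Segal_theorem}. Unitarity and the discreteness of the spectrum are used throughout, and we make no claim about non-unitary theories or theories with continuous spectrum. The constants in Theorem \ref{pants_theorem} depend on the theory, through the four-point functions which enter the constants $C_E$ of Proposition \ref{quadratic_prop}.
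\end{rem}

\end{section}

\end{document}
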